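\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\s}{{\mathbb S}}
\newcommand{\HH}{{\mathbb H}}

\begin{document}
\title{Symplectic symmetries and the recognition of $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed symplectic $4$-manifold with trivial canonical bundle and nonzero signature. We show that $M$ is diffeomorphic to a $K3$ surface if it has a nontrivial periodic symplectomorphism which fixes a surface, or one of prime order at least $11$. More precisely, a non-free symplectic action of prime order which is nontrivial on $H^{2,+}(M)$ is holomorphic for some $K3$ complex structure on $M$, except possibly when the order is $3$ and there are exactly three fixed points. Apart from this case, the smooth classification of these actions is the same as the holomorphic one.
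\end{abstract}

\maketitle

\section{Introduction}

A finite group action on a smooth $4$-manifold is called a {\it symplectic symmetry} if it preserves some symplectic form. Chen and Kwasik \cite{CK1} began the study of these actions with equivariant Seiberg-Witten-Taubes theory. For manifolds with trivial canonical class, nonzero signature and $b_2^+\geq2$, they proved that a homologically trivial symplectic symmetry is trivial, just as for automorphisms of $K3$ surfaces. Their work raises the question of how far the analogy goes. Are the symplectic symmetries of such a manifold in fact holomorphic?

This contains a question about the manifold itself. Let $M$ be a closed symplectic $4$-manifold with trivial canonical bundle and nonzero signature. By Morgan-Szab\'o, Li and Bauer \cite{MS,Li,Ba}, $M$ has the integral homology and the intersection form of a $K3$ surface. It is a well-known problem whether $M$ is diffeomorphic to a $K3$ surface, or even simply connected (cf. \cite{D,Li}).

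Symmetry has been brought to bear on this problem in several ways. In \cite{CK2} it is shown that certain large groups force a symplectic homotopy $K3$ surface to have trivial canonical class. Chen \cite{C1,C2} proposed to determine the diffeomorphism type of a symplectic Calabi-Yau $4$-manifold from the resolution of its quotient by a symmetry, and he carried this out in several cases with $b_1>0$. Topological restrictions on the quotient orbifolds have recently been obtained by Jo and Park \cite{JP}. For $b_1=0$ we know of no earlier theorem of this kind which identifies the manifold or the action.

For an action of $G$ on $M$, let $b_G^{2,+}$ be the maximal dimension of a positive definite subspace of $H^2(M;\R)^G$. For a holomorphic action on a $K3$ surface, $b_G^{2,+}=1$ means that the holomorphic $2$-form is not invariant. A symplectic $\Z_p$-action on $M$ which fixes a surface has $b_G^{2,+}=1$, by Corollary 2.2 of \cite{CK1}. All actions below are effective. We begin with involutions.

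\vspace{3mm}

\noindent{\bf Theorem A:}\hspace{2mm}{\em Let $M$ be a closed symplectic $4$-manifold with trivial canonical bundle and nonzero signature, and let $g$ be a symplectic involution of $M$ which fixes a surface. Then there is a complex structure on $M$ for which $M$ is a $K3$ surface and $g$ is holomorphic.}

\vspace{3mm}

Every symplectic form on a $K3$ surface, with its usual orientation, has trivial canonical bundle \cite{T1}. Nikulin \cite{N} showed that the holomorphic involutions with $b_G^{2,+}=1$ form $75$ connected families. They are distinguished by their invariant lattices, and one of them consists of the free involutions. Hence we obtain

\vspace{3mm}

\noindent{\bf Corollary A:}\hspace{2mm}{\em Up to smooth conjugacy, a $K3$ surface has exactly $74$ involutions which fix a surface and preserve some symplectic form. Two of them are smoothly conjugate if and only if their invariant lattices are isometric.}

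\vspace{3mm}

The symplectic form is essential here. Fintushel, Stern and Sunukjian \cite{FSS} constructed infinitely many smooth involutions of a $K3$ surface, each fixing a surface, which are topologically but not smoothly conjugate.

Our main result treats all odd primes.

\vspace{3mm}

\noindent{\bf Theorem B:}\hspace{2mm}{\em Let $M$ be a closed symplectic $4$-manifold with trivial canonical bundle and nonzero signature. Let $G=\Z_p$, $p$ an odd prime, act symplectically on $M$ with $b_G^{2,+}=1$. If $p=3$, assume that the fixed-point set does not consist of exactly three points. Then there is a complex structure on $M$ for which $M$ is a $K3$ surface and $G$ acts holomorphically.}

\vspace{3mm}

In particular $p\leq 19$, and the action is smoothly conjugate to a member of one of the finitely many families classified by Artebani, Sarti and Taki \cite{AS,AST}. The two theorems give the following criterion, which has no hypothesis on the fundamental group or on the action in homology.

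\vspace{3mm}

\noindent{\bf Corollary B:}\hspace{2mm}{\em Let $M$ be a closed symplectic $4$-manifold with trivial canonical bundle and nonzero signature, with a symplectic action of a finite group. Then $M$ is diffeomorphic to a $K3$ surface in each of the following cases.
\begin{itemize}
\item[(a)] The action is not pseudofree, i.e., some nontrivial element fixes a surface.
\item[(b)] The order of the group has a prime factor $p\geq 11$.
\end{itemize}}

\vspace{2mm}

\noindent{\bf Remarks:}\hspace{2mm}
(1) Three kinds of prime order actions are not covered: those with $b_G^{2,+}=3$, free involutions, and $\Z_3$-actions with exactly three fixed points. For the first two kinds the resolved quotient again has torsion canonical class, so passing to it does not simplify the problem. The third kind is a real gap in our result; see Example 3.5. Our conclusions concern smooth conjugacy. We do not assert that the given symplectic form is K\"ahler.

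(2) As in Chen's program, we pass to the resolved quotient. It is a rational surface containing a configuration $D$ of symplectic surfaces, and one has to show that $D$ is complex. Symplectic isotopy is known for smooth connected curves of low degree \cite{Sh,ST}, which covers the case of a smooth plane sextic. In general $D$ has many components of very negative square. We find a ruling whose fiber meets $D$ in at most four points, and we then make the cross-ratio of these points holomorphic by an argument in surface topology. That argument uses the binding ties of Stallings \cite{St}, and is close in spirit to Edmonds' theorem on branched coverings \cite{E} and to the Moishezon-Livn\'e classification of elliptic Lefschetz fibrations \cite{Mo}. The search for the ruling is guided by the invariant elliptic pencils used in the holomorphic classification \cite{AS,AST}.

\vspace{2mm}

Section 2 develops the general method and proves Theorem A. Section 3 finds the required rulings for odd $p$ and proves Theorem B and Corollary B. The lemma on maps between surfaces is proved in the appendix.

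\section{The Proof of Theorem A}

Throughout this section $M$ is as in the theorems, and $G=\Z_p$, for any prime $p$, acts symplectically with $b_G^{2,+}=1$ and $M^G\neq\emptyset$. Thus $H_1(M;\Z)=0$, $\chi(M)=24$ and $\text{sign}(M)=-16$. We write $S=H^2(M;\Z)^G$. In part 1 we study curves on the resolved quotient. In part 2 we prove a criterion for a configuration of surfaces to be complex, and apply it to $p=2$.

\vspace{2mm}

\noindent{\bf Part 1:}\hspace{2mm}
Let $(Y,\omega)$ be the minimal symplectic resolution of $M/G$ \cite{C1}. It has $b_1=0$ and $b_2^+=b_G^{2,+}=1$. It contains a union $D=\cup_i D_i$ of embedded symplectic surfaces, with positive transverse double points, such that $Y\setminus D=(M\setminus M^G)/G$. The $D_i$ are of two kinds.
\begin{itemize}
\item The {\it branch curves} are the images of the fixed surfaces. Each is disjoint from all other $D_i$.
\item The {\it exceptional curves} are spheres of square $\leq -2$. They form one Hirzebruch-Jung chain of determinant $p$ for each isolated fixed point.
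\end{itemize}
The space $S\otimes\Q$ is the orthogonal complement of the exceptional curves in $H^2(Y;\Q)$, with the form multiplied by $p$. The canonical class $K$ of $Y$ satisfies
\begin{equation}\label{CY}
K+B=0,\qquad B=\sum_i b_iD_i,\qquad b_i\in\tfrac1p\Z\cap[0,1).
\end{equation}
Here $b_i=1-\frac1p$ on a branch curve. On a chain the $b_i$ are all positive, unless the local representation lies in $SL_2(\C)$.

Since $H^1(M;\Z)=0$, the canonical bundle of $M$ is $M\times\C$, with $G$ acting on $\C$ by a character. If this character were trivial, then $Y$ would have trivial canonical bundle and $b_1=0$, hence $b_2^+=3$. So no local representation lies in $SL_2(\C)$, and all $b_i$ are positive. In particular $K\cdot\omega<0$, and $Y$ is a rational surface by \cite{Liu}. After a small perturbation we assume that $[\omega]$ is rational.

Let $J$ be an almost complex structure tamed by $\omega$. A {\it curve} is an irreducible $J$-holomorphic curve, and a {\it $(-n)$-curve} is an embedded $J$-holomorphic sphere of square $-n$. An integral class is {\it effective} if it is a sum of curves, possibly empty. A class $A$ is {\it forward} if $A^2\geq0$ and $\omega\cdot A\geq 0$. It is {\it nef} if it is forward and nonnegative on all curves. We put $\iota(A)=\frac12(A^2-K\cdot A)$, and we use the following standard facts.
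\begin{itemize}
\item[(F1)] Distinct curves intersect nonnegatively. Every curve $C$ satisfies $C^2+K\cdot C\geq-2$, with equality only for embedded spheres. This holds in any almost complex $4$-manifold.
\item[(F2)] Forward classes satisfy $A\cdot A'\geq\sqrt{A^2\,A'^2}$. If $A\neq0$ and $A^2=0$, then $A^\perp$ is negative semidefinite with kernel $\R A$. By (F1), only finitely many curves of negative square lie in such an $A^\perp$.
\item[(F3)] If $A$ is integral, $\iota(A)\geq0$, and $K-A$ is not effective, then $A$ is effective. If moreover $\iota(A)\geq1$, it has a representative through any given point. This follows from wall crossing and Taubes' theorem \cite{LL1,LL2,T2}; see \cite{Z}, \S2. The condition on $K-A$ holds whenever $\omega\cdot A\geq0$.
\end{itemize}

We say that $J$ is {\it adapted} to a finite union of curves if it is integrable in a neighborhood of that union. The next lemma is standard.

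\begin{lemma}\label{adapt}
Let $J$ be adapted to $R$, which may be empty. Let $R'$ be a finite union of embedded curves which has only transverse double points outside $R$. Then there is a tame $J'$, equal to $J$ near $R$, for which $R'$ is holomorphic and which is adapted to $R\cup R'$.
\end{lemma}

\begin{proof}
At a double point outside $R$, choose coordinates in which the branches are the complex axes and $J$ is standard at the origin. Near $R$ keep the given structure. This gives a holomorphic product neighborhood of each component of $R'$ near finitely many points. Extend it to a tubular neighborhood modeled on a holomorphic line bundle. The resulting complex structure can be taken $C^0$-close to $J$ near $R'$, so it can be interpolated with $J$ through tame structures.
\end{proof}

In particular there is a tame $J$ for which $D$ is holomorphic and which is adapted to $D$. From now on we consider only such $J$. We call $J$ {\it generic} if no $(-2)$-curve is disjoint from $D$. Such a sphere has index $-2$. It cannot lie in a regular neighborhood of $D$, since its class would then have square zero. So a perturbation away from $D$ makes $J$ generic. A curve $C\not\subset D$ has $K\cdot C=-B\cdot C\leq0$. Hence {\it for generic $J$, every curve of negative square is a component of $D$ or a $(-1)$-curve}.

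Let $X$ be an oriented $4$-manifold and $R$ a union of oriented surfaces in it. We say that the pair $(X,R)$ is {\it complex} if $X$ has an integrable complex structure for which these surfaces are complex curves, compatibly with the orientations.

\begin{lemma}\label{lift}
An almost complex structure on $Y$ which is integrable near $D$ and makes $D$ holomorphic lifts to a $G$-manifold equivariantly diffeomorphic to $M$. If $(Y,D)$ is complex, then $M$ has a $G$-invariant complex structure for which it is a $K3$ surface.
\end{lemma}

\begin{proof}
Contract the chains, and extend the covering $M\setminus M^G\to Y\setminus D$ to a finite normal covering $M'$. Over a branch curve this is a cyclic covering branched along a smooth curve. Over a contracted chain it is the universal covering of the link. So $M'$ is smooth, and the almost complex structure lifts to it.

By uniqueness of plumbed neighborhoods, $M$ and $M'$ are obtained from the same free $G$-manifold by attaching linear disc bundles and linear balls. The result does not depend on the attaching maps. For the disc bundles this is uniqueness of tubular neighborhoods. For the balls it holds because every diffeomorphism of a lens space is isotopic to an isometry \cite{Bo}.

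If the structure is integrable, then $M'$ is K\"ahler, since $b_1=0$. Its canonical class is a Seiberg-Witten basic class of $M$, so it is zero by \cite{T1}. Hence $M'$ is a $K3$ surface.
\end{proof}

Our task is therefore to show that $(Y,D)$ is complex. The first step is to find a nef class of square zero.

\begin{lemma}\label{iso}
If $S$ contains a nonzero vector of square zero, then there is a primitive nef class $W\in H^2(Y;\Z)$ with $W^2=0$ which is orthogonal to all exceptional curves.
\end{lemma}

\begin{proof}
Let $w\in S$ be nonzero, forward and of square zero, and suppose $w\cdot C<0$ for a curve $C$. The orthogonal projection $C'$ of $C$ to $S\otimes\Q$ is $C$ plus a nonnegative combination of exceptional curves. So $\omega\cdot C'>0$, and $C'^2<0$ by (F2).

Lift $J$ by Lemma \ref{lift}; the lift has $c_1=0$ by \eqref{CY}. The preimage $\tilde C$ of $C$, whose class is a positive multiple of $C'$, is the orbit of an irreducible curve $\Gamma$. By (F1), $-2\leq\Gamma^2\leq\Gamma\cdot\tilde C<0$. For $x\in S$ it follows that
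$$
\frac{2\,x\cdot\tilde C}{\tilde C^2}=\frac{2\,x\cdot\Gamma}{\Gamma\cdot\tilde C}\in\Z .
$$
Thus the reflection in $C'$ preserves $S$. It keeps $w$ forward and decreases $\omega\cdot w$, which lies in a discrete set of positive numbers. After finitely many reflections $w$ is nef.
\end{proof}

A {\it fiber class} is a nef integral class $F$ with $F^2=0$ and $K\cdot F=-2$. It is primitive, since $K$ is characteristic.

\begin{lemma}\label{Z}
Let $J$ be generic, and let $W$ be a primitive nef class with $W^2=0$. Then either $W$ is a fiber class or $K\cdot W=0$. In the second case $J$ can be changed, keeping it generic and $W$ nef, so that there is a composition of holomorphic blow-downs $\sigma:Y\to Z$ with the following properties. {\em(}We regard $H^2(Z)$ as a sublattice of $H^2(Y)$.{\em)}
\begin{itemize}
\item[(1)] $-K_Z=\sigma_\ast B=W$, and in $H^2(Z;\Z)$ the lattice $W^\perp/W$ is the negative definite lattice $E_8$.
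\item[(2)] Each blow-up in $\sigma$ is centered at a singular point of the support of the image of $B$.
\item[(3)] Every curve of negative square in $Z$ is a $(-1)$-curve, or a $(-2)$-curve contained in $\sigma(D)$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $K\cdot W=-B\cdot W\leq0$. Suppose $K\cdot W<0$. By (F3), $W$ has a representative through a point which lies on no negative curve in $W^\perp$. The component through this point lies in $W^\perp$. It is therefore a multiple of $W$ by (F2), and hence equal to $W$. Now (F1) gives $K\cdot W=-2$.

Suppose $K\cdot W=0$. Then all $D_i$ lie in $W^\perp$. The $(-1)$-curves in $W^\perp$ are disjoint, since otherwise the sum of two of them would be a multiple of $W$ with negative $K$-degree. Adapt $J$ to them. A curve in a regular neighborhood of their union with $D$ lies in $W^\perp$. By the finiteness in (F2), a small neighborhood contains no $(-2)$-curve disjoint from $D$, so we can make $J$ generic again by a perturbation outside it.

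The class $E$ of a $(-1)$-curve for the new $J$ is effective for the old $J$, by (F3). Hence $W\cdot E\geq0$, and $W$ is still nef. If $W\cdot E=0$, then $E$ is negative on one of the old negative curves in $W^\perp$. That curve is still holomorphic, so it equals $E$. Thus $J$ is now adapted to all negative curves in $W^\perp$.

Blow down $(-1)$-curves in $W^\perp$ successively until none is left, and call the result $Z$. Every curve $C\subset Z$ in $W^\perp$ has $K_Z\cdot C\geq0$. The class $A=K_Z+W$ has $\iota(A)=0$. The class $K-A$ is not effective, because it pushes forward to $-W$. So $A$ is effective, and its components lie in $W^\perp$. Hence $K_Z^2=K_Z\cdot A\geq0$, and $K_Z=-kW$ for an integer $k$, by (F2). We have $k\geq1$, since $\omega\cdot K_Z\leq\omega\cdot K<0$, and $k\leq1$, since $A$ is effective. Therefore $b_2(Z)=10$, and $W^\perp/W$ is even, unimodular and negative definite of rank $8$. This proves (1).

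By \eqref{CY}, the coefficient in $B$ of the curve created by a blow-up is one less than the multiplicity of the image of $B$ at the center. All coefficients lie in $[0,1)$, and (2) follows.

A negative curve in $Z$ has $K_Z$-degree $\leq0$, so it is a $(-1)$-curve or a $(-2)$-curve. Suppose a $(-2)$-curve is not in $\sigma(D)$. Its proper transform $C$ has $0\leq K\cdot C=-B\cdot C\leq0$. So $C$ is a $(-2)$-curve disjoint from $D$, which is impossible.
\end{proof}

A {\it $(-1)$-class} is a class $E\in H^2(Z;\Z)$ with $E^2=-1$ and $W\cdot E=1$. Any class of $W$-degree $1$ has odd square, so it becomes a $(-1)$-class after adding a multiple of $W$.

\begin{lemma}\label{sum}
Let $F=E+E'$, where $E,E'$ are $(-1)$-classes with $E\cdot E'=1$. If $F$ is nonnegative on the $(-2)$-curves of $Z$, then $F$ is a fiber class. Any such sum $F$, and any $(-1)$-class, can be made nonnegative on the $(-2)$-curves by repeatedly reflecting in a $(-2)$-curve on which it is negative.
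\end{lemma}

\begin{proof}
The difference of two distinct $(-1)$-classes lies in $W^\perp$ and is not a multiple of $W$. It has negative square, so the two classes intersect nonnegatively. Hence $F$ is nonnegative on all $(-1)$-curves. As $F^2=0$ and $W\cdot F=2$, the first assertion follows from Lemma \ref{Z}(3) and (F2). The classes in the second assertion are effective by (F3), and each reflection decreases their area. So the process stops.
\end{proof}

\noindent{\bf Part 2:}\hspace{2mm}
Let $X$ be a closed oriented $4$-manifold, and let $R$ be a union of oriented embedded surfaces with positive transverse double points. A {\it ruling of degree $n$} of $(X,R)$ is a smooth map $f:X\to\s^2$, together with a finite set $\Sigma\subset\s^2$ of {\it special values}, such that:
\begin{itemize}
\item over $\s^2\setminus\Sigma$, $f$ is an oriented sphere bundle, and $f|_R$ is an orientation-preserving covering of degree $n$;
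\item near $\Sigma$ and $f^{-1}(\Sigma)$ there are complex structures, compatible with the orientations, for which $f$ and $R$ are holomorphic, and no smooth fiber lies in $R$.
\end{itemize}
The components of $R$ which are not contained in fibers are called {\it horizontal}.

\begin{lemma}\label{ruling}
A fiber class $F$ gives a ruling of $(Y,D)$ of degree $D\cdot F=\sum_iD_i\cdot F$. The components of its reducible fibers are the negative curves in $F^\perp$. Its complex structure near the special fibers can be taken to agree with $J$ near $D$, and near the curves contracted by $\sigma$ when $\sigma$ is given.
\end{lemma}

\begin{proof}
By (F3), $F$ has a representative through every point, and its components lie in $F^\perp$. By (F1), (F2) and primitivity, the representative is either an embedded sphere of square zero, or its support is a connected component of the union of the negative curves in $F^\perp$. So there are finitely many reducible representatives. By automatic transversality, the irreducible ones are the fibers of a smooth sphere bundle structure on the complement of the reducible ones \cite{McD}.

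Adapt $J$ to the reducible representatives by Lemma \ref{adapt}. The class $F$ stays nef. No new reducible representative appears. Indeed, it would contain a $(-1)$-curve whose class is effective for the old $J$. That class would be a combination of the old components and $F$, and also orthogonal to all of them.

Since $K\cdot F<0$, each reducible representative can now be blown down step by step to a smooth rational curve of square zero. Such a curve has a holomorphic product neighborhood. We thus obtain a smooth map $f$ onto a closed surface, holomorphic near the reducible fibers. The surface is $\s^2$, as $Y$ is simply connected.

By positivity of intersections, the restriction of $f$ to a horizontal component is open and discrete. It is therefore a topological branched covering, and its local degrees are the intersection multiplicities with the fibers. So only finitely many smooth fibers meet $D$ in fewer than $D\cdot F$ points. Adapt $J$ to these as well. As before, no reducible fiber is created. The fibers we have kept account for all the ramification allowed by the Riemann-Hurwitz formula, so no tangency is created either.
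\end{proof}

We say that a ruling is {\it in general position} if the horizontal components meet each reducible fiber transversely at distinct smooth points, and $R$ meets each smooth fiber with local multiplicities at most $2$. This can always be arranged by a small isotopy of $R$. Indeed, near a reducible fiber each horizontal component defines a line bundle of nonnegative degree on all components of the fiber. Such a bundle is generated by its sections, so the component can be moved holomorphically into general position. Near a smooth fiber one then perturbs the defining polynomials. The perturbations are cut off over annuli in the base where $R$ is a covering, and the new critical values are added to $\Sigma$.

Now consider a ruling of degree $4$. Extend the given complex structures on the fibers near $\Sigma$ to all fibers. On the universal covering of $\s^2\setminus\Sigma$, the cross-ratio of the four points of $R$ in a fiber has the form $\lambda(\tau)$, where $\lambda$ is the modular function and $\tau$ is a map to the upper half plane $\HH$. The map $\tau$ is equivariant for a homomorphism
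$$
\rho:\pi_1(\s^2\setminus\Sigma)\to PSL_2(\Z).
$$
Its $j$-invariant extends to a map $j:\s^2\to\P^1$ which is holomorphic near $\Sigma$ and has all its poles in $\Sigma$. We normalize $j$ to take the values $0$ and $1$ at the points of $\HH$ of order $3$ and $2$. Let $d$ be the sum of the orders of the poles.

At a special value which is not a pole, the local monodromy of $\rho$ has order $1$, $2$ or $3$. In the last two cases we call the value an {\it elliptic point}. Since $\Gamma(2)\subset PSL_2(\Z)$ is torsion free, a loop around an elliptic point of order $m$ permutes the four points by a permutation of order divisible by $m$. The {\it exponent} of the elliptic point is the integer $k$, $0<k<m$, such that the local monodromy rotates $\HH$ by the angle $2\pi k/m$.

\begin{lemma}\label{dessin}
Suppose that one of the following holds.
\begin{itemize}
\item[(a)] There are at most three elliptic points, and $d=0$.
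\item[(b)] There are at most two elliptic points. If there are two, both of order $3$ and exponent $2$, then $d=4$ and no pole has order $3$.
\end{itemize}
Then there is a $\rho$-equivariant map $\tau'$, equal to $\tau$ near the poles, which is holomorphic for a complex structure on $\s^2$ extending the given one near $\Sigma$.
\end{lemma}

The proof is in the appendix. The lemma leads to the following criterion.

\begin{proposition}\label{crit}
If $(X,R)$ has a ruling of degree $3$, or a ruling of degree $4$ which satisfies {\em(a)} or {\em(b)} of Lemma \ref{dessin}, then $(X,R)$ is complex.
\end{proposition}

\begin{proof}
Suppose the degree is $3$. Extend the given complex structures to the base and to all fibers. Locally over $\s^2\setminus\Sigma$, identify the fibers with $\P^1$ so that the three points become $0,1,\infty$. The transition functions are constant, so we get a complex structure over $\s^2\setminus\Sigma$ for which $R$ is holomorphic. It agrees with the given one near the special fibers.

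Suppose the degree is $4$. Join $\tau_0=\tau$ to $\tau_1=\tau'$ by equivariant maps $\tau_s$ which are holomorphic near $\Sigma$ and independent of $s$ near the poles. Near the other special values, use linear interpolation in a disc model of $\HH$ centered at a fixed point of the local monodromy. The path extends globally because $\HH$ is contractible.

Over the universal covering of $\s^2\setminus\Sigma$, take the trivial $\P^1$-bundle with the sections $0,1,\infty,\lambda(\tau_s)$. Let each deck transformation act by the M\"obius maps which induce the same permutation of the sections as for $s=0$. The quotients form a smooth family of sphere bundles with $4$-sheeted multisections. For $s=0$ we recover $(X,R)$ over $\s^2\setminus\Sigma$. It remains to fill in the special fibers for all $s$. At a pole we use the original fiber.

Let $U$ be the part of $X$ over a small disc, with coordinate $z$, around a special value which is not a pole. Let $m$ be the order of the local permutation of the four points, and let $\Delta$ be the disc with coordinate $u=z^{1/m}$. The four sections extend to disjoint holomorphic sections of $\P^1\times\Delta$. The group $\Z_m$ acts faithfully on the central fiber. The quotients $(\P^1\times\Delta)/\Z_m$ have cyclic quotient singularities of a type independent of $s$, so their minimal resolutions $V_s$ form a smooth family. In each $V_s$, the central fiber and the images of the sections form a normal crossing divisor.

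The surfaces $U$ and $V_0$ are bimeromorphic, and isomorphic away from the central fibers. So $U$ is obtained from $V_0$ by a sequence of blow-ups in the central fiber, followed by a sequence of blow-downs. Each center is either a node of the normal crossing divisor or a smooth point of one of its components, so it extends to a smooth family of such points. Perform these blow-ups and the corresponding blow-downs for every $s$. We obtain a smooth family $(U_s,R_s)$ with $(U_0,R_0)=(U,R\cap U)$. The curves $R_s$ all have embedded resolutions with the same weighted dual graph. Hence, like $R_0$, they have smooth components and transverse double points.

We now have a smooth family of closed pairs $(X_s,R_s)$, all diffeomorphic to $(X_0,R_0)=(X,R)$. The pair $(X_1,R_1)$ is complex, because $\tau'$ is holomorphic.
\end{proof}

\noindent{\bf Proof of Theorem A}

\vspace{2mm}

Here $p=2$. No local representation lies in $SL_2(\C)$, so there are no isolated fixed points. Thus $D$ is smooth, $B=\frac12D$, and $M$ is the double covering of $Y$ branched along $D$. By Lemma \ref{lift} it suffices to show that $(Y,D)$ is complex.

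If $b_2(Y)=1$, then $D$ is a smooth symplectic sextic in $\C\P^2$. It is isotopic to a complex curve by \cite{Sh,ST}.

Otherwise $S\otimes\Q=H^2(Y;\Q)$ contains a nonzero vector of square zero, and Lemmas \ref{iso} and \ref{Z} apply. If $W$ is not a fiber class, take a $(-1)$-class $E$ on $Z$ and a class $v\in W^\perp$ on $Z$ with $v^2=-4$. Adding a multiple of $W$ to $v$, we may assume $E\cdot v=2$. Then $E'=E+v$ is a $(-1)$-class with $E\cdot E'=1$, and Lemma \ref{sum} applies. In either case there is a fiber class $F$ for a generic $J$. We have $D\cdot F=-2K\cdot F=4$. Put the corresponding ruling in general position.

The double covering is then a genus one fibration of $M$, holomorphic near its singular fibers, with the same function $j$. It is relatively minimal, as the intersection form of $M$ is even. We use Kodaira's table of singular fibers (\cite{BPV}, Chapter V). A fiber of $f$ which contains no component of $D$ is smooth or consists of two $(-1)$-curves. By general position, its preimage has type $I_0$, $I_1$ or $I_2$. Every other fiber has a nonreduced preimage. So the elliptic points come from fibers of type $IV^\ast$, $III^\ast$ and $II^\ast$. Their Euler numbers are $8$, $9$ and $10$, and only $II^\ast$ has order $3$ and exponent $2$.

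The Euler numbers of the fibers add up to $24$. Hence there are at most three elliptic points, and if there are three then $d=0$. If there are two fibers of type $II^\ast$, then the remaining ones have type ${}_mI_n$, and $d=4$. A pole of order $3$ would give a triangle of spheres, one of which is fixed pointwise. The other two would be invariant and not fixed, so their common point would be an isolated fixed point. This is impossible. Proposition \ref{crit} now shows that $(Y,D)$ is complex.
\hfill$\Box$

\section{Symplectic $\Z_p$-actions of odd order}

In this section $p$ is odd and $b_G^{2,+}=1$. The action has a fixed point, since $p$ does not divide $\text{sign}(M)$, so the results of Section 2 apply. We take $J$ generic and look for a ruling to which Proposition \ref{crit} applies. We first dispose of the case in which Lemma \ref{iso} is not available.

\begin{lemma}\label{arith}
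The lattice $S$ contains a nonzero vector of square zero, unless $p=5$ and $S$ has rank $2$.
\end{lemma}

\begin{proof}
The lattice $S$ is even, of signature $(1,r-1)$, and $p-1$ divides $22-r$. In particular $r$ is even. Its dual is the orthogonal projection of $H^2(M;\Z)$, which lies in $\frac1pS$. Hence $\det S=-p^a$ for some $a$. If $r\geq6$, use Meyer's theorem.

If $r=4$, then $p=3$, $7$ or $19$. So $-p^a$ is not a square in $\Q_p$, and $S$ is isotropic over $\Q_p$. At the other primes it is even and unimodular of rank $4$, hence isotropic. The Hasse-Minkowski theorem applies.

If $r=2$, then $p=3$, $5$ or $11$, and $p^a\equiv1\bmod4$ because $S$ is even. For $p\neq5$ this forces $p^a$ to be a square, so $S$ is isotropic.
\end{proof}

\begin{lemma}\label{five}
If $p=5$ and $S$ has rank $2$, then there is a fiber class $F$ with $D\cdot F=3$.
\end{lemma}

\begin{proof}
There are two possible chains. One is a single $(-5)$-curve, with coefficient $\frac35$. The other is a $(-3)$-curve and a $(-2)$-curve, with coefficients $\frac25$ and $\frac15$. Let $n_1$ and $n_2$ be their numbers. By \eqref{CY}, a branch curve of genus $h$ has square $10(h-1)$. Let $t$ be the sum of $h-1$ over the branch curves. The Lefschetz fixed point theorem and the equation $B^2=K^2=10-b_2(Y)$ give
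$$
n_1+n_2-2t=-1,\qquad \tfrac15(32t-9n_1-2n_2)=8-n_1-2n_2 .
$$
Hence $n_1=0$, $n_2=1$ and $t=1$. So there is a branch curve $C$ of genus $h\geq2$. Since $S$ has signature $(1,1)$, there is at most one other branch curve, and it is a sphere. Thus $h\leq3$.

The class $K+C$ has $\iota=h-1$, so it is effective by (F3). If an effective class $A$ is negative on a curve $\Gamma$, then $A-\Gamma$ is effective, and $\iota(A-\Gamma)\geq\iota(A)$ by (F1). Repeating this, we obtain a nef class $L$ with $\iota(L)\geq h-1$ and $C\cdot L\leq C\cdot(K+C)=2h-2$. By (F2), $L^2\leq\frac25(h-1)<1$. So $L^2=0$, and Lemma \ref{Z} shows that $L=kF$ for a fiber class $F$, with $k\geq h-1$. Hence $C\cdot F\leq2$.

Let $\Gamma$ be the exceptional curve of square $-n$, and let $x=F\cdot\Gamma$. Applying (F2) to $C$ and $F+\frac xn\Gamma$ gives $10x^2\leq4n$. So $x=0$ for $n=2$, and $x\leq1$ for $n=3$. Now $B\cdot F=2$ forces $F$ to meet the $(-3)$-curve once and the branch curves twice.
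\end{proof}

In the remaining cases we have a class $W$ as in Lemma \ref{iso}. If it is a fiber class, then $(1-\frac1p)D\cdot W=B\cdot W=2$, so $p=3$ and $D\cdot W=3$. We may therefore assume that $K\cdot W=0$, and consider $\sigma:Y\to Z$ as in Lemma \ref{Z}.

Every component of $\sigma(D)$ is orthogonal to $K_Z$ and to $\sigma_\ast B$. By Kodaira's argument (\cite{BPV}, V.7; see also \cite{CK1}, \S3), each connected component of $\sigma(D)$ has the form of a fiber of an elliptic fibration, possibly smooth. Let $\Lambda_1,\dots,\Lambda_N$ be these connected components, with their usual multiplicities. Each has a component of multiplicity one. Their classes are $\Lambda_\alpha=k_\alpha W$, with $k_\alpha$ a positive integer, and
\begin{equation}\label{deg}
\sigma_\ast B=\sum_\alpha\frac{a_\alpha}{p}\Lambda_\alpha,\qquad a_\alpha\in\{1,\dots,p-1\},\qquad\sum_\alpha a_\alpha k_\alpha=p .
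\end{equation}
We call the types $I_n^\ast$, $IV^\ast$, $III^\ast$, $II^\ast$ {\it starred}. Put $\delta_\alpha=p-1-a_\alpha$, and define $\epsilon_\alpha$ by the type of $\Lambda_\alpha$:
$$
\begin{array}{c|cccccccc}
\Lambda_\alpha & I_n & II & III & IV & I_n^\ast & IV^\ast & III^\ast & II^\ast\\ \hline
\epsilon_\alpha & 0&2&3&4&6&8&9&10
\end{array}
$$

\begin{lemma}\label{euler}
We have $12\delta_\alpha\leq p\,\epsilon_\alpha$ for each $\alpha$, and $\sum_\alpha\delta_\alpha=p-2$.
\end{lemma}

\begin{proof}
Fix $\Lambda=\Lambda_\alpha$ and drop the index. Let $\tilde\Lambda\subset M$ be the set lying over $\Lambda$. We claim that
\begin{equation}\label{loc}
\chi(\tilde\Lambda)=p\,\chi(\Lambda)-12\delta .
\end{equation}
We do not know that $\Lambda$ is a fiber of a holomorphic fibration, so we compute in a model.

Let $U$ be a relatively minimal elliptic fibration with a section, over a small disc with coordinate $t$, whose central fiber has the same type as $\Lambda$. The singular points of the reduced curve $\Lambda$ have no moduli. By Lemma \ref{Z}(2), we can perform on $U$ the same blow-ups as on $Z$, and we obtain a copy of the part of $D$ and $B$ over $\Lambda$. Contract the chains, make the base change $t=s^p$, and normalize. Call the result $\tilde U$.

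A component of multiplicity $u$ in the blown-up fiber has coefficient in $B$ congruent to $au/p$ modulo $\Z$. So it lies in $D$ if and only if $p\nmid u$. Thus the covering is totally ramified along $D$ and unramified elsewhere. As in Lemma \ref{lift}, $\tilde U$ is smooth. Its central fiber has Euler number $\chi(\tilde\Lambda)$, since both numbers are obtained by the same count of strata.

Let $\eta$ be a nowhere vanishing holomorphic $2$-form on $U$. On the blown-up surface, $t^{-a/p}\eta$ has divisor $-B$. Hence $s^{-a}\eta$ is holomorphic and nowhere vanishing on $\tilde U$. In particular $\tilde U$ is relatively minimal. Write $\eta=dt\wedge\theta$ and $s^{-a}\eta=ds\wedge\tilde\theta$. Then $\theta$ and $\tilde\theta$ are minimal differentials for the two fibrations, and $\tilde\theta=ps^{\delta}\theta$. The discriminant has weight $12$. For a minimal differential, its order of vanishing is the Euler number of the fiber. This proves \eqref{loc}.

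Let $n\geq0$ be the order of the pole of the $j$-invariant of $U$. Then $\chi(\Lambda)=\epsilon+n$ and $\chi(\tilde\Lambda)\geq pn$, which gives the inequality. Away from the $\Lambda_\alpha$, the manifold $M$ is a $p$-sheeted covering of $Z$, and $\chi(Z)=12$. So \eqref{loc} gives $24=12p-12\sum_\alpha\delta_\alpha$.
\end{proof}

\begin{proposition}\label{list}
One of the following holds, after renumbering if necessary.
\begin{itemize}
\item[(1)] $N=2$, $k_1=k_2=1$, and $\Lambda_1$ is starred.
\item[(2)] $N=2$, $k_1=k_2=1$, $p=3$, $\Lambda_1$ has type $IV$, and $\Lambda_2$ is not starred.
\item[(3)] $N=1$, $k_1=p$, and the pair $(p,\Lambda_1)$ is one of
$$
(3,I_n^\ast),\ (5,IV^\ast),\ (5,III^\ast),\ (7,III^\ast),\ (7,II^\ast),\ (11,II^\ast).
$$
\item[(4)] $p=3$, and $M^G$ consists of three points.
\end{itemize}
\end{proposition}

\begin{proof}
By Lemma \ref{euler}, $\sum_\alpha a_\alpha=(N-1)(p-1)+1$. Comparing with \eqref{deg}, either $N=2$ and $k_1=k_2=1$, or $N=1$, $a_1=1$ and $k_1=p$.

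Suppose $N=2$ and neither $\Lambda_\alpha$ is starred. Then $\delta_1,\delta_2$ are integers at most $p/3$ with sum $p-2$. So $p=3$ and, say, $\delta_1=1$. This forces $\epsilon_1=4$, and we are in case (2).

Suppose $N=1$. Then $12(p-2)\leq p\,\epsilon_1$. Moreover all multiplicities in $\Lambda_1$ are less than $p$, as $b_i<1$. This leaves the pairs in (3) and the pair $(3,IV)$. For the latter, the three components have coefficient $\frac13$, so they are exceptional curves. For $p=3$ each chain is a single $(-3)$-curve. So $\sigma$ blows up the triple point, creating a curve of coefficient $0$, and by Lemma \ref{Z}(2) it blows up nothing else. Hence $D$ consists of three $(-3)$-curves, and we are in case (4).
\end{proof}

\noindent{\bf Proof of Theorem B}

\vspace{2mm}

By Lemmas \ref{lift} and \ref{ruling}, Proposition \ref{crit} and the discussion above, it remains to show that $(Y,D)$ is complex in cases (1), (2) and (3) of Proposition \ref{list}. All classes below lie in $H^2(Z;\Z)$. The components of $\Lambda_1$ span a root lattice $Q\subset W^\perp/W=E_8$. For the types $IV$, $I_n^\ast$, $IV^\ast$, $III^\ast$, $II^\ast$ it is $A_2$, $D_{n+4}$, $E_6$, $E_7$, $E_8$ respectively. In particular $n\leq4$.

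\vspace{1.5mm}

{\it Cases (1) and (2).} By Lemma \ref{sum} there is a $(-1)$-class $E$ which is nonnegative on the components of $\Lambda_1$. Since $E\cdot\Lambda_1=1$, it has degree $1$ on a component $C_1$ of multiplicity one, and degree $0$ on the others.

Suppose $Q$ is not $D_7$, $D_8$ or $E_8$. Then its orthogonal complement in $E_8$ contains a root. Lift the root to a class $v\in W^\perp$ with $E\cdot v=1$, and put
$$
F=(E+C_1)+(E+v).
$$
On $\Lambda_1$, this class has degree $1$ on each neighbor of $C_1$ and degree $0$ on the other components.

Suppose $Q$ is $D_7$, $D_8$ or $E_8$. Let $C_1,\dots,C_k$ be the chain from $C_1$ to the nearest trivalent vertex of the dual graph. Let $C',C''$ be the other two neighbors of $C_k$. With $A=E+C_1+\dots+C_k$, put
$$
F=(A+C')+(A+C'').
$$
One of $C',C''$ is an end of the graph, and the other has exactly one further neighbor. The class $F$ has degree $1$ on that neighbor and degree $0$ on the other components of $\Lambda_1$.

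In both cases $F$ is the sum of two $(-1)$-classes with product $1$. By Lemma \ref{sum}, it becomes a fiber class after reflections in components of $\Lambda_2$. These do not change its degrees on $\Lambda_1$. Also $F\cdot\Lambda_2=2$, and $F$ is orthogonal to the curves contracted by $\sigma$.

In case (1), $C_1$ has only one neighbor, so $D\cdot F\leq 1+2=3$. Equality holds, since $B\cdot F=2$ and $b_i<1$. Hence $(Y,D)$ is complex.

In case (2), $D\cdot F=4$, and $\Lambda_1$ contributes two sections. Put the ruling of $(Y,D)$ in general position. An elliptic point must have order $2$, and must be a critical value of a horizontal component $\Gamma$ of degree $2$ which comes from $\Lambda_2$. If $\Gamma$ is a sphere, there are only two such values. Otherwise $\Gamma=\Lambda_2$ is a smooth torus, and $\sigma$ is an isomorphism near it. To treat this case we recall the reducible fibers of a holomorphic ruling which consist of $(-1)$-curves and $(-2)$-curves:
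\begin{itemize}
\item[($\ast$)] Such a fiber is either a reduced chain, or it consists of two $(-2)$-curves of multiplicity one together with components of multiplicity two.
\end{itemize}
Here $C_1$ is the only $(-2)$-curve of $Z$ in $F^\perp$, so all fibers in $Z$ are reduced. By general position, $\Gamma$ is ramified only on smooth fibers, and these give poles of $j$. So there are no elliptic points. In either case Proposition \ref{crit} applies.

\vspace{1.5mm}

{\it Case (3).} Write $\Lambda=\Lambda_1$. Choose two ends $C,C'$ of its dual graph and a third component $C''$, with the following multiplicities:
$$
\begin{array}{cccccc}
(3,I_n^\ast)&(5,IV^\ast)&(5,III^\ast)&(7,III^\ast)&(7,II^\ast)&(11,II^\ast)\\ \hline
1,1,1&1,1,3&1,1,3&1,2,4&1,2,4&2,3,6
\end{array}
$$
In each case the multiplicities add up to $p$. We claim that, for a suitable choice, there is a $(-1)$-class $E$ of degree $1$ on $C,C',C''$ and of degree $0$ on the other components.

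Take any $(-1)$-class $E_0$. Since $E_0\cdot\Lambda=p$, the differences between the required degrees and those of $E_0$ define an element of the dual lattice $Q^\ast$. It suffices that this element be the restriction of a vector of $E_8$. For then we add a lift of that vector to $E_0$, and correct by a multiple of $W$. If $Q$ is $E_6$, $E_7$ or $E_8$, its discriminant is squarefree. So $Q$ is primitive in $E_8$, and $E_8\to Q^\ast$ is onto. If $Q=D_{n+4}$, the four choices of three ends give the four classes of $Q^\ast/Q$, and one of them gives an element of $Q$. This proves the claim.

Put $F=(E+C)+(E+C')$. It has degree $0$ on $C$ and $C'$. On any other component $\Gamma$ its degree is $2E\cdot\Gamma+C\cdot\Gamma+C'\cdot\Gamma\geq0$, and these degrees add up to $4$. By Lemma \ref{sum}, $F$ is a fiber class. The curves contracted by $\sigma$ lie in reducible fibers. So the ruling of Lemma \ref{ruling} descends to a ruling of degree $4$ of the normal crossing pair $(Z,\Lambda)$. Put it in general position.

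By Lemma \ref{Z}(3) and ($\ast$), an elliptic point has order $2$ and comes from a nonreduced fiber. Such a fiber gives a congruence $F\equiv T+T'\bmod2$, where $T,T'$ are components of $\Lambda$. Three such fibers would give two independent relations modulo $2$ among the components of $\Lambda$. But $\Lambda=pW$ is nonzero modulo $2$, so the space of relations injects into the kernel of $Q/2Q\to E_8/2E_8$. This kernel has dimension at most one, because $Q$ has discriminant at most $4$ and hence index at most $2$ in its saturation. So there are at most two elliptic points, and $(Z,\Lambda)$ is complex by Proposition \ref{crit}.

By Lemma \ref{Z}(2), $Y$ is obtained from $Z$ by repeatedly blowing up nodes of the total transform of $\Lambda$. Up to diffeomorphism, this operation does not depend on the complex structure near the node. Since $D$ is a union of components of the total transform, $(Y,D)$ is complex.
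\hfill$\Box$

\vspace{3mm}

\noindent{\bf Proof of Corollary B}

\vspace{2mm}

(a) Some subgroup $G$ of prime order fixes a surface. Then $b_G^{2,+}=1$, and Theorem A or Theorem B applies.

(b) Let $G$ be a subgroup of order $p\geq11$. By Theorem B it suffices to exclude $b_G^{2,+}\geq2$. In that case, by Lemma 2.1 and Corollary 2.2 of \cite{CK1}, the canonical bundle is equivariantly trivial, and $M^G$ consists of $n$ points with local representations in $SL_2(\C)$. The resolution $Y$ of $M/G$ has trivial canonical bundle and $b_1=0$, so it has the homology of a $K3$ surface. From $24=\frac1p(24-n)+np$ we get $n=24/(p+1)$, so $p=11$ or $23$. The exceptional curves then span a negative definite lattice of rank $n(p-1)\geq20$, whereas $b_2^-(Y)=19$.
\hfill$\Box$

\vspace{3mm}

We end with the case which is left open in Theorem B.

\begin{example}
There are holomorphic $\Z_3$-actions on $K3$ surfaces with exactly three fixed points \cite{AS}, so case (4) of Proposition \ref{list} does occur. For any symplectic action of this kind, $Y=\C\P^2\#10\overline{\C\P^2}$, and $D$ consists of three disjoint $(-3)$-spheres with $D_1+D_2+D_3=-3K$. Every fiber class has $D\cdot F=6$, so Proposition \ref{crit} never applies. By Lemma \ref{lift}, the exception in Theorem B would be removed by showing that every such triple of symplectic spheres is complex. We do not know whether this is true.
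\end{example}

\vspace{3mm}

\centerline{\bf Appendix: Proof of Lemma \ref{dessin}}

\vspace{3mm}

Suppose $d=0$. Then the image of $\rho$ is generated by at most three elements of finite order with product $1$. Such elements have a common fixed vertex in the tree of $PSL_2(\Z)=\Z_2\ast\Z_3$ (\cite{Se}, I.6.5). So the image is finite, and we take $\tau'$ constant.

Suppose $d>0$, so that (b) holds. We shall modify $\tau$ equivariantly, keeping it unchanged near the poles, until $j$ is a branched covering. The special values which are neither poles nor elliptic points play no role, since $\tau$ extends over them.

Let $\ell$ be the line $\text{Re}\,j=\frac12$ in $\C$. Call the half plane containing $0$ {\it white}, and the one containing $1$ {\it black}. The preimage of $\ell$ cuts $\HH$ into tiles. A white tile is an ideal triangle with stabilizer $\Z_3$, and a black tile is an ideal bigon with stabilizer $\Z_2$.

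Make $j$ transverse to $\ell$, and let $\mathcal G=j^{-1}(\ell\cup\{\infty\})$. It consists of a graph and some circles. The graph has $d$ edges, and a vertex of valence $2n$ at each pole of order $n$. The {\it faces}, i.e., the components of $\s^2\setminus\mathcal G$, are colored white and black. Each edge or circle has one color on each side. The monodromy of a face lies in the stabilizer of a tile.

We use the following move. Let $\gamma$ be an embedded arc in a face, avoiding the elliptic points, with its ends on edges or circles. Suppose $\tau$ maps the two ends of a lift of $\gamma$ to the same side of a tile. Then we can push the image of $\gamma$ across that side, by a homotopy supported near $\gamma$. This changes $\mathcal G$ by a band surgery along $\gamma$.

\vspace{1.5mm}

(1) {\it We may assume that $\mathcal G$ is connected.} If it is not, take a component which contains a pole. Some face is adjacent both to it and to another component. Join the two components by an arc $\gamma$ in this face. Sliding the first end of $\gamma$ along the boundary of the face past a corner moves its image to the next side of the tile. So after passing at most two corners, the move applies. A graph with even valences has no separating edge, so the surgery merges the two components. We conclude by induction.

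Now there are no circles, and every face is a disc. Let $P$ be a face with $v\geq1$ corners, and put $m=3$ or $2$ according as $P$ is white or black. The elliptic points in $P$ have order $m$. Comparing monodromies shows that their exponents $k_i$ satisfy
$$
\textstyle\sum_ik_i\equiv v\bmod m .
$$

(2) {\it We may assume that $\sum_ik_i\leq v$ for every face.} There are at most two elliptic points. So the inequality can fail only for a white face with $v=1$ which contains two points of exponent $2$. In that case $d=4$. There is exactly one other white face, and it has three corners. The black faces are either two bigons or one quadrilateral.

The white faces and the black faces define two permutations of the four edges. The cycle lengths of their product are the orders of the poles. In the case of two bigons, these permutations are a $3$-cycle and a double transposition. Their product is a $3$-cycle, which is excluded by (b).

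So there is one black quadrilateral. Join, inside it, the edge of the white monogon to the opposite edge. These edges are two corners apart, so they map to the same side of a black tile, and the move applies. It merges the two white faces into one disc with $v=4$, and cuts the quadrilateral into two bigons. The inequality now holds.

\vspace{1.5mm}

(3) {\it Construction of $\tau'$.} Orient each edge as part of the boundary of its white face. Since $j$ is holomorphic near the poles, it maps the edge from the initial end of $\ell$ to the terminal end. After a homotopy it maps the edge homeomorphically onto $\ell$. Then $j$ maps the boundary of a face $P$ with $v$ corners to $\ell\cup\{\infty\}$ by a covering of degree $v$.

Identify the half plane of the same color with a disc centered at $0$ or $1$. Extend the boundary covering to a branched covering of this disc by $P$, equal to $j$ near the corners. By (2), we can require the preimage of the center to consist of the elliptic points in $P$, with local degrees $k_i$, and $(v-\sum_ik_i)/m$ further points of local degree $m$. A Blaschke product provides a model.

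The $m$-th root of this branched covering is a map to a tile. Its monodromy lies in $\Z_m$ and is determined by the $k_i$, so it agrees with $\rho$ on $P$. These maps fit together along the edges to give a $\rho$-equivariant map $\tau'$, whose $j$-invariant is an orientation-preserving branched covering $\s^2\to\P^1$. It is holomorphic for the complex structure pulled back from $\P^1$, and this structure agrees with the given one near the poles.

Finally, precompose with a homeomorphism of $\s^2$ which is isotopic to the identity relative to $\Sigma$ and to a neighborhood of the poles. We can choose it so that the complex structure becomes smooth and agrees with the given one near all of $\Sigma$.
\hfill$\Box$

\end{document}
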